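\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Discontinuity and continuity of topological entropy]
{Discontinuity and continuity of topological entropy for partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saghin and Yang conjectured that topological entropy is continuous among partially hyperbolic diffeomorphisms with one-dimensional center, and in particular in dimension three. We disprove both conjectures with a smooth one-parameter family on a $3$-manifold. We also extend their continuity theorem: in every dimension, the entropy is continuous at any such diffeomorphism whose center segments grow sublinearly, or which has one minimal strong foliation.
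\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topological entropy $h$ as a function on $\PH(M)$, the space of $C^1$ partially hyperbolic diffeomorphisms of a closed manifold $M$ with one-dimensional center. Saghin and Yang \cite{SY} proved that $h$ is continuous near the time-one map of an Anosov flow. They conjectured that it is continuous on all of $\PH(M)$ (their Conjecture~1), or at least when $\dim M=3$ (their Conjecture~2). Our main result is that both conjectures are false.

\begin{main}\label{t.A}
There is a closed $3$-manifold $M$ with the following property. For every $R>1$ there is a $C^\infty$ family $(f_\eps)_{0\le\eps\le\eps_0}$ of partially hyperbolic diffeomorphisms of $M$ such that
$$
h(f_0)>R\,\bigl(1+h(f_\eps)\bigr)\qquad\text{for all } 0<\eps\le\eps_0 .
$$
\end{main}

Thus continuity fails even in the $C^\infty$ topology, and the jump can be arbitrarily large. Products give counterexamples in every dimension $d\geq5$.

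Our second result extends the theorem of \cite{SY}. A \emph{center curve} is a unit speed $C^1$ curve $\gamma:\R\to M$ tangent to the center bundle, and $W^s(\gamma)$ is the union of the strong stable leaves through its points.

\begin{main}\label{t.B}
Let $f\in\PH(M)$, where $M$ has any dimension. Suppose that $f$ or $f^{-1}$ satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] There is a compact invariant family of center curves covering $M$ (for instance an invariant center foliation) such that every compact segment $I$ of one of these curves satisfies $\liminf_{n\to\infty}\frac1n\operatorname{length}(f^n(I))=0$.
\item[(b)] Every strong unstable leaf meets $W^s(\gamma)$, for every center curve $\gamma$.
\end{enumerate}
Then $h$ is continuous at $f$ in the $C^1$ topology. Condition \textup{(b)} is $C^1$ open, and it holds whenever the strong unstable foliation is minimal.
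\end{main}

For the maps treated in \cite{SY}, and more generally for discretized Anosov flows \cite{Ma}, the iterates of a segment of a center leaf have bounded length, so (a) applies. Theorem~\ref{t.B} assumes neither dynamical coherence nor transitivity.

Upper semicontinuity of $h$ on $\PH(M)$ is due to Liao, Viana and Yang \cite{LVY}, so the question is about lower semicontinuity. With a two-dimensional center it fails: Hua, Saghin and Xia \cite{HSX} gave an example in which an invariant set of large entropy disappears under perturbation.

With a one-dimensional center, the earlier results that we know are all positive. Yang and Zhang \cite{YZ} and D\'iaz, Gelfert and Santiago \cite{DGS} approximate nonhyperbolic measures by horseshoes, using blenders and the minimality of both strong foliations. Zhang \cite{Zh} proves continuity near mostly expanding diffeomorphisms whose strong stable foliation is minimal. Theorem~\ref{t.B} shows that one minimal foliation is enough. Wu \cite{Wu} allows any center dimension, but assumes subexponential growth of the center derivative and uniform growth of all unstable disks.

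The example for Theorem~\ref{t.A} is made of two blocks. The first is a variant of the blocks of Bonatti--Langevin \cite{BL} and Barbot \cite{Ba}. It is glued with a large power of a Dehn twist, an ingredient taken from the anomalous examples of \cite{BPP,BGP,BZ,BGHP}. The second block is the new ingredient. It gives each passage through the blocks a real \emph{label}, which cannot decrease as long as it lies in a long interval $[-L,L]$. Orbits with label $0$ go around quickly and carry a large entropy. A small perturbation forces the labels to increase strictly. All recurrent labels are then large in absolute value, and such orbits go around slowly.

For Theorem~\ref{t.B} we use, as in \cite{SY}, a family of unstable disks that reproduces itself robustly. To find it we lift a measure to the space of center curves, in the spirit of Crovisier's central models \cite{Cr}.

Section~2 collects the preliminaries. Theorems~\ref{t.A} and~\ref{t.B} are proved in Sections~3 and~4. The Appendix treats the other dimensions.

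\section{Definitions and preliminary results}

\subsection{Partial hyperbolicity and center curves}

A diffeomorphism $f$ belongs to $\PH(M)$ if it has an invariant dominated splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s\ne0$ uniformly contracted, $E^u\ne0$ uniformly expanded and $\dim E^c=1$. This is a $C^1$ open condition. We use an adapted metric \cite{Go}. The distances along strong leaves are $d_s,d_u$, and $W^s_r(x),W^u_r(x)$ are the closed balls in these leaves.

The following form of the cone criterion does not require continuous cones.

\begin{Lem}\label{l.cone}
Let $f$ be a $C^1$ diffeomorphism of $M^d$. Suppose that each tangent space has linear coordinates $(\xi,\zeta)\in\R\times\R^{d-1}$ whose Euclidean norm is uniformly comparable to the Riemannian one. Suppose that for some $\theta<1$ the map $Df$ sends $\{|\zeta|\le|\xi|\}$ into $\{|\zeta|\le\theta|\xi|\}$, and that $\inf_x\|Df^n(x)\|$ grows exponentially. Then $f$ has a dominated splitting $E^{cs}\oplus E^u$ with $E^u$ one-dimensional and uniformly expanded.
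\end{Lem}

\begin{proof}
Projectively, $Df$ sends the unit ball into the ball of radius $\theta$, so it contracts the Hilbert metric by a uniform factor \cite{Bi}. Hence the image of the cone under $Df^n$ has exponentially small angular diameter.

Let $s_1\ge s_2$ be the two largest singular values of $Df^n(x)$, with right singular vectors $e_1,e_2$. For a uniform $c>0$ there is a unit vector $v$ such that $|\langle v,e_1\rangle|\ge c$ and both $v$ and $v+ce_2$ lie in the cone. The angle between their images is at least a constant times $s_2/s_1$. So $s_2/s_1$ is exponentially small, uniformly in $x$. By \cite[Theorem~A]{BG} this is equivalent to the existence of the dominated splitting. Finally, $\|Df^n|E^u\|$ is comparable to $\|Df^n\|$.
\end{proof}

Fix $f\in\PH(M)$. The set $X$ of all center curves is compact for the topology of locally uniform convergence. By Peano's theorem the map $\pi(\gamma)=\gamma(0)$ is onto $M$. Reparametrizing $f\circ\gamma$ by arc length defines a homeomorphism $F$ of $X$, and increasing homeomorphisms $f^n_\gamma$ of $\R$ fixing $0$, such that
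$$
f^n(\gamma(t))=(F^n\gamma)\bigl(f^n_\gamma(t)\bigr),\qquad n\in\Z .
$$
The family in Theorem~\ref{t.B}(a) is, precisely, a compact $F$-invariant subset of $X$ that projects onto $M$. Every ergodic measure of $f$ lifts to an ergodic measure of $F$ on such a subset.

The local strong stable disks through a short center arc form a $C^1$ manifold tangent to $E^s\oplus E^c$ \cite{BBI,RRU}. Since the bundles are continuous and transverse, this gives the usual local product structure.

\begin{Lem}\label{l.product}
There are $\delta>0$ and $C\ge1$, valid in a $C^1$ neighborhood of $f$, with the following property. Put $\rho=\delta/2C$. If $d(x,\gamma(t))\le\rho$, then there is exactly one pair $(q,t')$ with
$$
q\in W^u_\delta(x)\cap W^s_\delta(\gamma(t')),\qquad |t'-t|\le\delta .
$$
It depends continuously on $(x,\gamma,t)$. Moreover $d_u(x,q)$, $d_s(q,\gamma(t'))$ and $|t'-t|$ are at most $C\,d(x,\gamma(t))\le\delta/2$.
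\end{Lem}

\subsection{Topological entropy}

We use the following known facts.
\begin{enumerate}
\item[(E1)] The entropy is upper semicontinuous on $\PH(M)$ \cite{LVY}.
\item[(E2)] Let $f\in\PH(M)$, and let $\mu$ be ergodic with nonzero center exponent and $h_\mu(f)>0$. Then $f$ has hyperbolic basic sets with entropy arbitrarily close to $h_\mu(f)$ \cite{Ge}. These persist, so $\liminf_{g\to f}h(g)\ge h_\mu(f)$.
\item[(E3)] The exponential growth rate of the volume of $g^n(D)$ is at most $h(g)$. This holds if $g\in\PH(M)$ and $D$ is a strong unstable disk \cite{HHW}, and also if $g$ is $C^\infty$ and $D$ is a smooth compact arc \cite{Yo}.
\item[(E4)] Every $C^1$ diffeomorphism satisfies $h(g)\le\dim M\cdot\lim_n\frac1n\log\sup_x\|Dg^n(x)\|$ (apply \cite[Theorem~3.2.9]{KH} to the iterates of $g$).
\item[(E5)] If $\mu$ is ergodic and $B_n(x,r)$ denotes the Bowen ball, then for $\mu$-almost every $x$ one has $\lim_{r\to0}\liminf_n-\frac1n\log\mu(B_n(x,r))=h_\mu(f)$ \cite{BK}.
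\end{enumerate}

\section{Proof of Theorem \ref{t.A}}

The construction has two parameters: a number $L\ge1$, chosen first, and a large integer $m$. Put $N=2\pi m$ and $S^1=\R/2\pi\Z$. For $x\in S^1$ let
$$
w(x)=-\sin x\cos x,\qquad \ell(x)=-\log|\tan x|\in[-\infty,+\infty].
$$
Then $w\ell'=1$, so $\ell$ increases at unit speed along the flow of $w$.

Each block carries a vector field $Z$. We multiply the block by a circle with coordinate $\varphi\in\R/\Z$ and consider $\hat Z=Z+\partial_\varphi$. The entrance and the exit of each product will be $3$-tori with coordinates $(x,y,\varphi)\in S^1\times S^1\times\R/\Z$.

\subsection{The first block}

Let $\Sigma$ be the torus $(\R/\pi\Z)^2$, with coordinates $(\alpha,\beta)$, minus the two disks
$$
\{\cot^2\alpha+\tan^2\beta<\tfrac14\}\quad\text{and}\quad\{\tan^2\alpha+\cot^2\beta<\tfrac14\}.
$$
On $P=\Sigma\times S^1$, with last coordinate $z$, put
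$$
Z=-2\sin\alpha\cos\alpha\,\partial_\alpha+\sin\beta\cos\beta\,\partial_\beta+N(2\cos^2\alpha-\sin^2\beta)\,\partial_z .
$$
In time $\tau$ the flow multiplies $\tan\alpha$ by $e^{-2\tau}$ and $\tan\beta$ by $e^\tau$. So it enters $P$ transversely along the boundary of the first disk, and leaves transversely along the boundary of the second. Direct differentiation shows that
$$
J^s=z-N\log\Bigl|\frac{\cos\beta}{\sin\alpha}\Bigr|,\qquad
J^u=z-N\log\Bigl|\frac{\sin\beta}{\cos\alpha}\Bigr|-N\varphi
$$
are first integrals of $\hat Z$ where they are defined. They take values in $S^1$, and $J^u$ is well defined because $m$ is an integer. The function $J^s$ is smooth near the entrance, $J^u$ is smooth near the exit, and
\begin{equation}\label{e.J}
J^u-J^s=N\bigl(-\log|\tan\alpha\tan\beta|-\varphi\bigr).
\end{equation}
Define the boundary coordinates by
\begin{align*}
\text{entrance:}&\quad(\cot\alpha,\tan\beta)=\tfrac12(\cos x,\sin x),\quad y=J^s;\\
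\text{exit:}&\quad(\cot\beta,\tan\alpha)=\tfrac12(\cos y,\sin y),\quad x=J^u.
\end{align*}
The product $\tan\alpha\tan\beta$ equals $\tan x$ at the entrance and $\tan y$ at the exit.

\begin{Lem}\label{l.transit}
An orbit entering at $(x,y,\varphi)$ leaves if and only if $s=\ell(x)$ is finite. It then leaves after a time $r(s)\ge\max(1,|s|/2)$, at a point $(x',y',\varphi+r(s))$ such that $y'$ is in the same quadrant as $x$ and
$$
\ell(y')=\sigma(s):=s+r(s),\qquad x'=y+N(s-\varphi).
$$
The function $\sigma$ is an increasing diffeomorphism of $\R$, independent of $L$ and $m$.
\end{Lem}

\begin{proof}
If $s=\pm\infty$, then $(\alpha,\beta)$ converges to $(0,0)$ or to $(\frac\pi2,\frac\pi2)$. Otherwise the exit is reached when $\sin y'=4e^{-2r}/\cos x$ and $\cos y'=4e^{-r}/\sin x$. This gives the quadrant, the value of $\ell(y')$, and the equation
$$
16e^{-4r}(1+e^{-2s})+16e^{-2r}(1+e^{2s})=1 .
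$$
Hence $r\ge\max(\log4,\,s,\,-s/2)$, and implicit differentiation gives $r'>-\frac12$. The formula for $x'$ is \eqref{e.J}.
\end{proof}

We set $\sigma(\pm\infty)=\pm\infty$.

\subsection{The second block}

Choose three smooth functions on $\R$:
\begin{itemize}
\item $v\ge0$, vanishing exactly on $[-L,L]$;
\item $\psi$, equal to the identity on $[-L-3,L+3]$, with $\psi'(s)>0$ for $|s|<L+4$ and $\psi'(s)=0$ otherwise;
\item $\Psi$, even and convex, with $\Psi(s)=|s|$ for $|s|\ge1$.
\end{itemize}
Extend $\psi$ to $\pm\infty$ by continuity. Define smooth functions of $(x,y)\in S^1\times S^1$ by
$$
I=\psi(\ell(y)),\quad a=\psi(\sigma(\ell(x))),\quad b=I-1,\quad O=\tfrac12\bigl(a+b-\Psi(a-b)\bigr).
$$
The function $O$ is a smoothed minimum:
\begin{equation}\label{e.min}
\min(a,b)-\tfrac12\le O\le\min(a,b),\qquad O=\min(a,b)\ \text{ if }|a-b|\ge1 .
\end{equation}
Put
$$
Q=\{(x,y,t):O(x,y)\le t\le I(y)\},\qquad Z=w(x)\partial_x+w(y)\partial_y-v(t)\partial_t .
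$$
On both boundary components of $Q\times\R/\Z$ we use the coordinates $(x,y,\varphi)$.

\begin{Lem}
The flow enters $Q$ transversely along $\{t=I\}$ and leaves transversely along $\{t=O\}$.
\end{Lem}

\begin{proof}
We need $v(I)+ZI>0$ and $v(O)+ZO>0$. Note that $ZI=Zb\ge0$ and $Za\ge0$, and that $ZO$ is a convex combination of $Za$ and $Zb$. So only the cases $|I|\le L$ and $|O|\le L$ need attention.

If $|I|\le L$ then $ZI=1$. If $|O|\le L$ then $\min(a,b)\in[-L,L+\frac12]$. Each of $a,b$ that has positive weight in the convex combination is within $1$ of this minimum, so it lies in $[-L,L+\frac32]$. In that range $Za=\sigma'>0$ and $Zb=1$, respectively.
\end{proof}

Glue the exit of each of $P\times\R/\Z$ and $Q\times\R/\Z$ to the entrance of the other, by the identity in the coordinates $(x,y,\varphi)$. Use flow boxes of $\hat Z$ as charts along the gluing tori. The result is a smooth closed $4$-manifold with a smooth vector field $\hat Z$, and a smooth map $\varphi$ to $\R/\Z$ with $\hat Z\varphi=1$. Let
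$$
M=\{\varphi=0\},\qquad f_0=\text{the time-one map of $\hat Z$, restricted to $M$}.
$$
The block $Q$ is a thickened torus, and at $\varphi=0$ the functions $J^s,J^u$ differ from $z$ by real-valued functions. So $M$ is obtained from $\Sigma\times S^1$ by gluing its two boundary tori, exchanging the base and fiber circles. Its diffeomorphism type does not depend on $L$ or $m$. The term $N\varphi$ in $J^u$ is the Dehn twist mentioned in the Introduction.

Fix a smooth function $\chi\ge0$, supported in the interior of $Q$ and positive on the surface $\{t=(I+O)/2\}$. Replacing $Z$ by $Z+\eps\chi\,\partial_t$ in $Q$, for $0\le\eps\le1$, defines a $C^\infty$ family $f_\eps$ of diffeomorphisms of $M$.

\subsection{Partial hyperbolicity}

In this subsection $\eps=0$. Constants may depend on $L$, but not on $m$.

\begin{Lem}\label{l.frames}
Each block has a coframe $(\theta^u,\theta^c,\theta^s)$, smooth up to signs, in which the derivative of the flow of $Z$ is given by
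$$
\dot\xi^u=\lambda^u\xi^u,\qquad\dot\xi^c=\lambda^c\xi^c+e_1\xi^u+e_2\xi^s,\qquad\dot\xi^s=\lambda^s\xi^s .
$$
The coefficients do not depend on $m$, and for some $\omega>0$,
$$
\lambda^u\ge\max(0,\lambda^c)+\omega,\qquad\lambda^s\le\min(0,\lambda^c)-\omega,\qquad|e_1|,|e_2|\le\omega/8 .
$$
\end{Lem}

\begin{proof}
On $Q$ let $\Gamma=I+a-t$. Then $Z\Gamma=ZI+Za+v\ge0$. Where $Z\Gamma=0$ we have $|t|\le L$, $|\ell(y)|\ge L+4$ and $|\sigma(\ell(x))|\ge L+4$. The inequality $t\le I$ then forces $\ell(y)\ge L+4$. Next, $O\le t$ and \eqref{e.min} force $\ell(x)<\sigma(\ell(x))\le-L-4$. At such points $w'(x)>\frac12$, $w'(y)<-\frac12$ and $v'(t)=0$. Take
$$
\theta^u=e^{K\Gamma}dx,\qquad\theta^c=dt,\qquad\theta^s=e^{-K\Gamma}dy .
$$
Then $e_1=e_2=0$, $\lambda^u=w'(x)+KZ\Gamma$, $\lambda^c=-v'(t)$ and $\lambda^s=w'(y)-KZ\Gamma$. By compactness the required inequalities hold for large $K$.

On $P$ take the restrictions of $\cos\alpha\sin\beta\,dJ^u/N$ and $\sin\alpha\cos\beta\,dJ^s/N$ to the levels of $\varphi$:
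\begin{align*}
\theta^u&=-\sin\alpha\sin\beta\,d\alpha-\cos\alpha\cos\beta\,d\beta+\cos\alpha\sin\beta\,dz/N,\\
\theta^s&=\cos\alpha\cos\beta\,d\alpha+\sin\alpha\sin\beta\,d\beta+\sin\alpha\cos\beta\,dz/N .
\end{align*}
Since $J^u$ and $J^s$ are first integrals,
\begin{align*}
\lambda^u&=Z\log|\cos\alpha\sin\beta|=2\sin^2\alpha+\cos^2\beta,\\
\lambda^s&=Z\log|\sin\alpha\cos\beta|=-2\cos^2\alpha-\sin^2\beta .
\end{align*}
These vanish only at the centers of the removed disks. In the basis $(d\alpha,d\beta,dz/N)$, the cross product of $\theta^u$ and $\theta^s$ corresponds to the vector field
$$
V=-\sin\alpha\cos\alpha\,\partial_\alpha+\sin\beta\cos\beta\,\partial_\beta+N(\cos^2\alpha-\sin^2\beta)\,\partial_z .
$$
This field has no zero on $P$, so $\theta^u$ and $\theta^s$ are independent, with common kernel $\R V$. It is transverse to $\partial P$. It also commutes with $Z$, because both fields are constant in the coordinates $(\log|\tan\alpha|,\log|\tan\beta|,J^s)$.

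Choose $\theta^c$ so that $\theta^c(V)$ is a positive constant and $\ker\theta^c$ is tangent to $\partial P$ along $\partial P$. We take its coefficients in the above basis to depend only on $(\alpha,\beta)$. Then $\lambda^c=0$. Multiplying $\theta^c$ by a small constant makes $e_1,e_2$ as small as required.
\end{proof}

Next we compare the two coframes along the gluing tori. There, the tangent space of a level of $\varphi$ and the tangent space of the torus are both identified with the quotient by $\R\hat Z$. A form $\theta$ on the former corresponds to $\theta-\theta(Z)\,d\varphi$ on the latter. On the gluing tori put
$$
U=dx-w(x)\,d\varphi,\qquad S=dy-w(y)\,d\varphi .
$$
We write $\doteq$ for equality up to a factor that is independent of $m$ and bounded away from $0$ and $\infty$.

\begin{Lem}\label{l.jump}
On the boundary of $Q$ we have $\theta^u\doteq U$ and $\theta^s\doteq S$, and the change of coframe from $(\theta^u,\theta^c,\theta^s)$ to $(U,d\varphi,S)$ does not depend on $m$. For $P$ we have
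\begin{align*}
\text{at the entrance:}&\quad\theta^u\doteq U+w(x)\,dy/N,\quad\theta^c\doteq d\varphi,\quad\theta^s\doteq dy/N;\\
\text{at the exit:}&\quad\theta^u\doteq dx/N,\quad\theta^c\doteq d\varphi,\quad\theta^s\doteq S-w(y)\,dx/N .
\end{align*}
\end{Lem}

\begin{proof}
The claims for $Q$ are immediate. The claim for $\theta^c$ on $P$ holds because its kernel is tangent to $\partial P$.

At the entrance of $P$ we have $J^s=y$, so \eqref{e.J} gives $dJ^u/N=dy/N+U/w(x)$. Also $\cos\alpha\sin\beta=-\frac14w(x)\sin\alpha\cos\beta$ there, and $\sin\alpha\cos\beta\ne0$. At the exit we have $J^u=x$ and $dJ^s/N=dx/N-S/w(y)$. Also $\sin\alpha\cos\beta=-\frac14w(y)\cos\alpha\sin\beta$ there, and $\cos\alpha\sin\beta\ne0$. The formulas follow, and they extend by continuity to the zeros of $w$.
\end{proof}

\begin{Prop}\label{p.ph}
If $m$ is large, then $f_0\in\PH(M)$.
\end{Prop}

\begin{proof}
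Call $k=|(\xi^c,\xi^s)|/|\xi^u|$ the \emph{slope} of a vector. Inside a block, Lemma~\ref{l.frames} gives $\dot k\le-\frac78\omega k+\frac18\omega$. Hence $\dot k\le-\omega k/2$ whenever $k\ge\frac13$.

Fix $A_Q\ge1$ such that, at the entrance of $Q$, the direction $\{d\varphi=S=0\}$ has slope at most $A_Q/4$. We follow a vector of slope at most $A_Q$ in $Q$ across the two gluings, using Lemma~\ref{l.jump} and $|w|\le\frac12$.

At the exit of $Q$ it satisfies $|d\varphi|+|S|\le c_1|U|$, and so $|dy|\le c_1|U|$. For $N\ge c_1$ we get $|U+w(x)dy/N|\ge|U|/2$. So in the coframe of $P$ its slope is at most $A_P/2$, for a constant $A_P\ge1$. The change of coframe multiplies $|\xi^u|$ by at least a constant $c_2>0$.

At the exit of $P$, a vector of slope at most $A_P$ satisfies $|d\varphi|+|S|\le c_3|dx|/N$. For large $N$ this gives $|U|\ge|dx|/2$ and $|d\varphi|+|S|\le2c_3|U|/N$. So for large $N$ its slope in the coframe of $Q$ is at most $A_Q/2$. The change of coframe multiplies $|\xi^u|$ by at least $c_4N$, which we may assume to exceed $\max(1,1/c_2)$.

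Assign each point of a gluing torus to the block that it enters. Consider the cones of slope at most $A_Q$ on $Q$ and at most $A_P$ on $P$. By the above, $Df_0$ maps each cone into the cone at the image point narrowed by the factor $\max(e^{-\omega/2},\frac12)$. Since the two kinds of crossing alternate, vectors in the cones satisfy
\begin{equation}\label{e.expand}
|\xi^u(\tau')|\ge\min(1,c_2)\,e^{\omega(\tau'-\tau)}|\xi^u(\tau)|\qquad\text{for }\tau'\ge\tau .
\end{equation}
Lemma~\ref{l.cone} gives a dominated splitting $E^{cs}\oplus E^u$ with $E^u$ an expanded line bundle.

The conclusions of Lemmas~\ref{l.frames} and~\ref{l.jump} are symmetric under reversing time and exchanging $x$ with $y$, $U$ with $S$, and $u$ with $s$. So for large $m$ the same argument gives a dominated splitting $E^s\oplus E^{cu}$ with $E^s$ a contracted line bundle. Put $E^c=E^{cs}\cap E^{cu}$.
\end{proof}

\subsection{The entropy before and after the perturbation}

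The \emph{label} of an entrance into $Q$ at $(x,y,\varphi)$ is $\ell(y)$. Let $s_0=\sigma^{-1}(0)=-r(s_0)$ and $T_0=3-s_0$. These are absolute constants.

\begin{Prop}\label{p.lower}
For large $m$ we have $h(f_0)\ge T_0^{-1}\log(m/2-2)$.
\end{Prop}

\begin{proof}
Let $J=\{x\in(0,\frac\pi2):s_0-3\le\ell(x)\le s_0-2\}$, parametrized by $s=\ell(x)$. Consider an orbit entering $Q$ at $(x,\frac\pi4,\varphi)$ with $x\in J$. Its label is $0$, so $t=0$ throughout the passage.

Before time $s_0-s$ we have $O\le a<0$. At time $s_0-s\in[2,3]$ we have $a=0$ and $b\ge1$, so $O=0$ and the orbit leaves $Q$. At that moment $\ell(x)=s_0$ and $y=\arctan e^{s-s_0}$. By Lemma~\ref{l.transit} the orbit enters $Q$ again, after a total time $-s\le T_0$, at $(x',\frac\pi4,\varphi')$ with
$$
x'=\arctan e^{s-s_0}+N(s-\varphi),\qquad\varphi'=\varphi-s .
$$

Call a curve in the entrance of $Q$ \emph{admissible} if it lies in $\{y=\frac\pi4\}$ and is the graph over $J$ of a function $\varphi(s)$ with $|d\varphi/ds|\le\frac12$. Along such a curve $dx'/ds\ge N/2$ and $|d\varphi'/ds|\le\frac32$. Thus $x'$ increases by at least $\pi m$, and it runs through $J$ completely at least $m/2-2$ times. Each of these subarcs is sent to an admissible curve, because $|d\varphi'/d\ell(x')|\le(3/N)|w(x')|\le\frac12$.

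Start with the admissible curve $D=\{\varphi=0\}$. It is a smooth arc in $M$, tangent to the cones of Proposition~\ref{p.ph}. By induction it contains at least $(m/2-2)^j$ disjoint subarcs that are mapped onto admissible curves by the $j$-th return, in time at most $jT_0$. On an admissible curve $\int|U|=\int|w(x)|\,|1-d\varphi/ds|\,ds$ is bounded below. By \eqref{e.expand}, the length of $f_0^{\lceil jT_0\rceil}(D)$ is therefore at least a constant times $(m/2-2)^j$. Now apply (E3).
\end{proof}

\begin{Prop}\label{p.upper}
There is $C_L$, independent of $m$ and $\eps$, such that $h(f_\eps)\le\frac9L\log m+C_L$ for all $0<\eps\le1$.
\end{Prop}

\begin{proof}
Fix $\eps>0$. We claim that there is $c_\eps>0$ such that consecutive labels $\ell_j,\ell_{j+1}$ of any orbit satisfy
\begin{equation}\label{e.label}
\ell_j\ge-L\quad\Longrightarrow\quad\ell_{j+1}\ge\min(\ell_j+c_\eps,L).
\end{equation}
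The passage through $Q$ starts at $t=\psi(\ell_j)\ge\min(\ell_j,L)$. For $|t|\le L$ we have $\dot t=\eps\chi\ge0$, so no level in $[-L,L]$ can be crossed downwards. If $t$ reaches or starts in $[L,\infty)$, it stays there. Otherwise $t$ is nondecreasing, and it gains a definite amount $c_\eps$ when the orbit crosses the surface $\{t=(I+O)/2\}$. In both cases $t\ge\min(\ell_j+c_\eps,L)$ at the exit. There, by \eqref{e.min} and Lemma~\ref{l.transit},
$$
t=O\le a=\psi(\sigma(\ell(x)))=\psi(\ell_{j+1}).
$$
This proves \eqref{e.label}.

Consequently an orbit has at most $2L/c_\eps+1$ labels in $[-L,L)$. A passage through $P$ that ends with a label $|\sigma(s)|\ge L$ takes time $r(s)\ge L/3$, because $|\sigma(s)|\le|s|+r(s)\le3r(s)$. So in time $n$ an orbit enters $Q$ at most $3n/L+2L/c_\eps+2$ times.

Measure vectors in the coframes of Lemma~\ref{l.frames}. Inside the blocks, norms grow at an exponential rate at most $c_5$. By Lemma~\ref{l.jump}, entering $P$ multiplies norms by at most $c_5$, and entering $Q$ multiplies them by at most $c_5N$. Here $c_5\ge1$ depends on neither $m$ nor $\eps$. Hence
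$$
\lim_{n\to\infty}\frac1n\log\sup_M\|Df_\eps^n\|\le c_5+\frac3L\log(c_5^2N),
$$
and (E4) gives the result.
\end{proof}

To finish the proof of Theorem~\ref{t.A}, take $L>9RT_0$. For large $m$, Propositions~\ref{p.lower} and~\ref{p.upper} give $h(f_0)>R(1+h(f_\eps))$ for all $0<\eps\le1$. By Proposition~\ref{p.ph} and the openness of $\PH(M)$, the map $f_\eps$ is partially hyperbolic for all small $\eps$. \qed

\section{Proof of Theorem \ref{t.B}}

By (E1), (E2) and the variational principle, it is enough to prove
\begin{equation}\label{e.goal}
\liminf_{g\to f}h(g)\ge H:=h_\mu(f)
\end{equation}
for each ergodic measure $\mu$ with zero center exponent and $H>0$. Fix such a measure and an ergodic lift $\nu$ to $X$. Put
$$
Y=\{\gamma(t):\gamma\in\supp\nu,\ t\in\R\},
$$
and let $\delta,C,\rho$ be as in Lemma~\ref{l.product}.

\begin{Def}
A \emph{side} is one of the half-lines $[0,\infty)$ and $(-\infty,0]$. It is \emph{slow for $f$} if $\liminf_{n\to\infty}|f^n_\gamma(t)|/n=0$ for $\nu$-almost every $\gamma$ and every $t$ in that side.
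\end{Def}

\begin{Lem}\label{l.slow}
Each side is slow for $f$ or slow for $f^{-1}$.
\end{Lem}

\begin{proof}
Suppose that the positive side is slow for neither. The set of $\gamma$ for which $f^n_\gamma(t)\to\infty$ for some $t>0$ is invariant and has positive measure, so it has full measure. The same is true for $f^{-n}_\gamma$. By monotonicity in $t$, we can choose $t$ and then $n$ such that the sets $\{f^n_\gamma(t)>t\}$ and $\{f^{-n}_\gamma(t)>t\}$ both have measure greater than $\frac12$. But $f^{-n}_{F^n\gamma}=(f^n_\gamma)^{-1}$, so the second set has the same measure as $\{f^n_\gamma(t)<t\}$. This is a contradiction. The negative side is symmetric.
\end{proof}

Call a compact strong unstable disk $D$ \emph{good} if there is a side, slow for $f$, with the following property: for a set of $\gamma$ of positive $\nu$-measure, $D$ meets $W^s(\gamma(t))$ for some $t$ in that side. The main lemma says that good disks grow at rate at least $H$.

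\begin{Lem}\label{l.growth}
Let $D$ be good and let $\eps,R'>0$. For arbitrarily large $n$, the disk $f^n(D)$ contains at least $e^{n(H-\eps)}$ points within distance $\rho/4$ of $Y$ whose mutual unstable distances exceed $R'$.
\end{Lem}

\begin{proof}
A fixed number of additional iterates does not affect the statement. So it suffices to treat $R'=\delta$, and we may replace $D$ by an iterate. We may also replace $\eps$ in the conclusion by a fixed multiple of $\eps$.

After such an iteration there are $T>0$ and a set $G\subset\supp\nu$ of positive measure such that each $\gamma\in G$ has a point
$$
p_\gamma\in D\cap W^s_{\rho/4}(\gamma(t_\gamma)),
$$
with $t_\gamma$ in the slow side and $|t_\gamma|\le T$. By (E5) and the vanishing of the center exponent, we can shrink $G$ and find $r,A>0$ such that, for $\gamma\in G$ and $n\ge0$,
\begin{equation}\label{e.typical}
\mu(B_n(\gamma(0),r))\le Ae^{-n(H-\eps)},\qquad\|Df^n|E^c(\gamma(0))\|\le Ae^{\eps n/2}.
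\end{equation}

Fix $0<\eta\le\min(\rho/4,\,r/4C)$. Sampling curves at intervals of length $\eta/4$ shows that there is $K$ with this property: for every $l>0$, the set $X$ splits into at most $e^{K(l+1)}$ classes of curves that are $\eta$-close on $[-l,l]$. Put $\kappa=\eps/K$.

Let $G_n=\{\gamma\in G:|f^n_\gamma(\pm T)|\le\kappa n\}$, with the sign of the slow side. Almost every $\gamma\in G$ belongs to infinitely many $G_n$. By the Borel--Cantelli lemma, $\nu(G_n)\ge n^{-2}$ for infinitely many $n$. Fix a large such $n$. By \eqref{e.typical}, $G_n$ contains at least $A^{-1}n^{-2}e^{n(H-\eps)}$ curves whose base points are $(n,r)$-separated. By the pigeonhole principle we can keep at least $e^{n(H-(2\dim M+3)\eps)}$ of them, so that any two, $\gamma$ and $\gamma'$, satisfy:
\begin{enumerate}
\item $d(\gamma(0),\gamma'(0))\le e^{-2\eps n}$;
\item $\gamma,\gamma'$ are $\eta$-close on $[-T,T]$, and $F^n\gamma,F^n\gamma'$ are $\eta$-close on $[-\kappa n,\kappa n]$;
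\item $|t_\gamma-t_{\gamma'}|\le\eta$ and $|f^n_\gamma(t_\gamma)-f^n_{\gamma'}(t_{\gamma'})|\le\eta$.
\end{enumerate}
The points $f^n(p_\gamma)$ are within $\rho/4$ of $Y$. It remains to show that their mutual unstable distances exceed $\delta$.

Suppose that $d_u(f^np_\gamma,f^np_{\gamma'})\le\delta$ for two distinct curves. Let $x(\tau)$, $0\le\tau\le1$, go from $p_\gamma$ to $\gamma(t_\gamma)$ inside $W^s_{\rho/4}(\gamma(t_\gamma))$, and then along $\gamma$ to $\gamma(0)$. Let $t(\tau)$ be $t_\gamma$ on the first leg, and the parameter along $\gamma$ on the second. By (2), Lemma~\ref{l.product} applies to both triples
$$
\bigl(x(\tau),\gamma',t(\tau)\bigr)\quad\text{and}\quad\bigl(f^nx(\tau),F^n\gamma',f^n_\gamma(t(\tau))\bigr).
$$
It gives continuous pairs $(q(\tau),t'(\tau))$ and $(q_n(\tau),t'_n(\tau))$. We claim that
\begin{equation}\label{e.match}
\bigl(f^nq(\tau),f^n_{\gamma'}(t'(\tau))\bigr)=\bigl(q_n(\tau),t_n'(\tau)\bigr)\qquad\text{for all }\tau .
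\end{equation}
At $\tau=0$, by our assumption, (3) and uniqueness, both sides equal $(f^np_{\gamma'},f^n_{\gamma'}(t_{\gamma'}))$. The set where \eqref{e.match} holds is closed. It is also open: the right side satisfies the bounds of Lemma~\ref{l.product} with $\delta/2$, so for nearby $\tau$ the left side satisfies them with $\delta$, and uniqueness applies. This proves the claim.

Take $\tau=1$ and write $(q,t')=(q(1),t'(1))$. By (1), both $|t'|$ and $d_s(q,\gamma'(t'))$ are at most $Ce^{-2\eps n}$. By \eqref{e.match} and (2), $d_u(f^n\gamma(0),f^nq)\le C\eta$. The function $\log\|Df|E^c\|$ is uniformly continuous. So for large $n$, \eqref{e.typical} and induction on $k$ give
$$
|f^k_{\gamma'}(t')|\le Ae^{\eps k}|t'|\le ACe^{-\eps n},\qquad0\le k\le n .
$$
For these $k$ it follows that
$$
d(f^k\gamma(0),f^k\gamma'(0))\le C\eta+Ce^{-2\eps n}+ACe^{-\eps n}<r .
$$
This contradicts the separation of the base points.
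\end{proof}

\begin{Prop}\label{p.robust}
Inequality \eqref{e.goal} holds if both sides are slow for $f$. It also holds if one side is slow for $f$ and $f$ satisfies \textup{(b)}.
\end{Prop}

\begin{proof}
We first find $R>0$ and a compact set $\Lambda$, containing the $\rho/2$-neighborhood of $Y$, such that $W^u_R(x)$ is good for every $x\in\Lambda$.

If both sides are slow, let $\Lambda$ be the closure of that neighborhood and let $R=\delta$. Each $x\in\Lambda$ satisfies $d(x,\gamma_0(t))<\rho$ for some $\gamma_0\in\supp\nu$ and some $t$. Lemma~\ref{l.product} then applies to every $\gamma$ near $\gamma_0$, and one of the two sides occurs with positive measure.

In the second case take $\Lambda=M$. Say that the positive side is slow. Choose $\gamma_0\in\supp\nu$ and $t_k\to\infty$ such that $\gamma_0(\cdot+t_k)$ converges to a center curve $c$. Given $x$, condition (b) provides $q\in W^u(x)\cap W^s(c(\tau))$ for some $\tau$. Choose $j$, and then $k$, so large that
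$$
d\bigl(f^jq,f^j\gamma_0(t_k+\tau)\bigr)<\rho,\qquad f^j_{\gamma_0}(t_k+\tau)>\delta .
$$
These inequalities persist when $\gamma_0$ and $q$ are moved slightly. Apply Lemma~\ref{l.product} and pull back by $f^j$. This shows that the unstable disks of some fixed radius, centered at points near $x$, are good. Compactness gives a uniform $R$.

Now fix $\eps>0$. By Lemma~\ref{l.growth}, each $x\in\Lambda$ has an $n\ge1$ such that $f^n(W^u_{R+1}(x))$ contains at least $e^{n(H-\eps)}$ disjoint unstable disks of radius $R+3$, centered within $\rho/4$ of $Y$. Compact pieces of unstable leaves vary continuously with the point and the diffeomorphism. So for $g$ near $f$ and $x'$ near $x$, the set $g^n(W^u_{R+2}(x',g))$ contains as many disjoint unstable disks of $g$, of radius $R+2$ and centered in $\Lambda$.

Cover $\Lambda$ by finitely many such neighborhoods, with times $n_i$. For $g$ near $f$, the numbers $V_n=\inf_{x\in\Lambda}\operatorname{vol}g^n(W^u_{R+2}(x,g))$ satisfy
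$$
V_n\ge\min_i e^{n_i(H-\eps)}V_{n-n_i}\qquad\text{for }n\ge\max_i n_i .
$$
By induction $V_n$ is at least a positive constant times $e^{n(H-\eps)}$. So $h(g)\ge H-\eps$ by (E3).
\end{proof}

We now finish the proof of Theorem~\ref{t.B}. Since $h(g)=h(g^{-1})$, we may assume that $f$ itself satisfies (a) or (b). Under (a), choose $\nu$ on the given family of curves. Then both sides are slow, and Proposition~\ref{p.robust} applies. Under (b), the proposition applies if some side is slow for $f$. Otherwise both sides are slow for $f^{-1}$ by Lemma~\ref{l.slow}, and its first case applies to $f^{-1}$. This proves \eqref{e.goal}.

A dense unstable leaf passes within $\rho$ of $\gamma(0)$, so minimality implies (b) by Lemma~\ref{l.product}.

Finally, let $f$ satisfy (b), and suppose that $g_k\to f$ and that (b) fails for $g_k$ at a point $x_k$ and a center curve $\gamma_k$. Along a subsequence, $x_k\to x$ and $\gamma_k$ converges to a center curve $\gamma$ of $f$. There are $q\in W^u(x)$, $t$ and $j$ with $d(f^jq,f^j\gamma(t))<\rho$. For large $k$ the same inequality holds for $g_k$, $\gamma_k$ and some $q_k\in W^u(x_k,g_k)$. Lemma~\ref{l.product} then gives a contradiction. So (b) is open. \qed

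\section{Appendix: other dimensions}

\begin{Cor}
For all integers $d_s,d_u\ge2$ there is a closed manifold with a $C^\infty$ family of partially hyperbolic diffeomorphisms, with bundles of dimensions $(d_s,1,d_u)$, along which the entropy is discontinuous. In particular this happens in every dimension $d\ge5$.
\end{Cor}

\begin{proof}
Take a hyperbolic toral automorphism $A$ with stable dimension $d_s-1$ and unstable dimension $d_u-1$. For large $k$ the maps $f_\eps\times A^k$ are partially hyperbolic, with the center bundle of $f_\eps$. Their entropy is $h(f_\eps)+k\,h(A)$.
\end{proof}

We do not know whether the entropy can be discontinuous when exactly one of the two strong bundles is one-dimensional. In particular dimension four remains open, apart from the cases covered by Theorem~\ref{t.B} and by earlier work.

\begin{thebibliography}{BGHP}

\bibitem[Ba]{Ba} T. Barbot, \emph{Generalizations of the Bonatti--Langevin example of Anosov flow and their classification up to topological equivalence}, Comm. Anal. Geom. 6 (1998).

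\bibitem[Bi]{Bi} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem[BG]{BG} J. Bochi, N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009).

\bibitem[BGHP]{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence}, Geom. Topol. 24 (2020).

\bibitem[BGP]{BGP} C. Bonatti, A. Gogolev, R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples}, Invent. Math. 206 (2016).

\bibitem[BL]{BL} C. Bonatti, R. Langevin, \emph{Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem[BPP]{BPP} C. Bonatti, K. Parwani, R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms I: dynamically coherent examples}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

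\bibitem[BZ]{BZ} C. Bonatti, J. Zhang, \emph{Transverse foliations on the torus $\mathbb T^2$ and partially hyperbolic diffeomorphisms on $3$-manifolds}, Comment. Math. Helv. 92 (2017).

\bibitem[BBI]{BBI} M. Brin, D. Burago, S. Ivanov, \emph{On partially hyperbolic diffeomorphisms of $3$-manifolds with commutative fundamental group}, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004.

\bibitem[BK]{BK} M. Brin, A. Katok, \emph{On local entropy}, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Cr]{Cr} S. Crovisier, \emph{Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems}, Ann. of Math. 172 (2010).

\bibitem[DGS]{DGS} L. J. D\'iaz, K. Gelfert, B. Santiago, \emph{Weak$*$ and entropy approximation of nonhyperbolic measures: a geometrical approach}, Math. Proc. Cambridge Philos. Soc. 169 (2020).

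\bibitem[Ge]{Ge} K. Gelfert, \emph{Horseshoes for diffeomorphisms preserving hyperbolic measures}, Math. Z. 283 (2016).

\bibitem[Go]{Go} N. Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[HHW]{HHW} H. Hu, Y. Hua, W. Wu, \emph{Unstable entropies and variational principle for partially hyperbolic diffeomorphisms}, Adv. Math. 321 (2017).

\bibitem[HSX]{HSX} Y. Hua, R. Saghin, Z. Xia, \emph{Topological entropy and partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge Univ. Press, 1995.

\bibitem[LVY]{LVY} G. Liao, M. Viana, J. Yang, \emph{The entropy conjecture for diffeomorphisms away from tangencies}, J. Eur. Math. Soc. 15 (2013).

\bibitem[Ma]{Ma} S. Martinchich, \emph{Global stability of discretized Anosov flows}, J. Mod. Dyn. 19 (2023).

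\bibitem[RRU]{RRU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008).

\bibitem[SY]{SY} R. Saghin, J. Yang, \emph{Continuity of topological entropy for perturbation of time-one maps of hyperbolic flows}, Israel J. Math. 215 (2016); arXiv:1503.03926.

\bibitem[Wu]{Wu} W. Wu, \emph{On the continuity of topological entropy of certain partially hyperbolic diffeomorphisms}, arXiv:2108.13840.

\bibitem[YZ]{YZ} D. Yang, J. Zhang, \emph{Non-hyperbolic ergodic measures and horseshoes in partially hyperbolic homoclinic classes}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[Zh]{Zh} J. Zhang, \emph{Entropy properties of mostly expanding partially hyperbolic diffeomorphisms}, arXiv:2401.12465.

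\end{thebibliography}

\end{document}
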